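\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbf R}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathbf W}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lane--Emden equations with data up to the boundary]
{Quasilinear equations of Lane--Emden type\\ with measure data up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Phuc and Verbitsky characterized by a capacity condition the compactly supported measures $\om$ for which the Dirichlet problem for
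$$-\Delta_p u=u^q+\ep\,\om,\qquad u\ge 0,$$
in a bounded domain $\Om\subset\RR^n$ is solvable for some $\ep>0$. In domains with uniformly thick complement we replace compact support by the bound $\om(B_r(y))=O(r^{n-pq/(q-p+1)})$ for $y\in\partial\Om$. At the critical exponent $q=n(p-1)/(n-p)$ this bound holds for every finite measure.

Above the critical exponent, and for $p\ne2$, the bound cannot be relaxed by any unbounded factor, whatever capacity is used: there are two data for which the problem is solvable, while for their sum it is not.

We also prove a comparison principle for arbitrary nonnegative measures, including those which charge sets of zero $p$-capacity. It gives uniqueness of the renormalized solution to $-\Delta_pu=\mu$ for every finite $\mu\ge0$, and a least solution of the Lane--Emden equation in any domain in which a supersolution exists.
\end{abstract}

\maketitle

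\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{model}
-\Delta_pu=u^q+\ep\,\om,\quad u\ge0\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
\end{equation}
and with its analogue for operators $\dv\A(x,\nabla u)$ of $p$-Laplace type. Here $1<p<n$, $q>p-1$, and $\om$ is a nonnegative measure on a domain $\Om\subset\RR^n$. When $\Om$ is bounded and $\om$ is finite, we call $\om$ \emph{admissible} if \eqref{model} has a renormalized solution $u\in L^q(\Om)$ for some $\ep>0$. We shall use the exponents
$$q_*=\frac{n(p-1)}{n-p},\qquad \tau=\frac p{q-p+1},\qquad \sigma=n-\tau q=n-p-\tau(p-1).$$
Note that $\sigma$ has the sign of $q-q_*$.

The basic results on \eqref{model} are due to Phuc and Verbitsky \cite{PV1}. They solved the existence problem on $\RR^n$. In a bounded domain they proved that a \emph{compactly supported} $\om$ is admissible if and only if
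\begin{equation}\label{PVcap}
\om(E)\le C\,\Capa(E)\qquad\text{for all compact sets }E,
\end{equation}
where $\Capa$ is the Bessel capacity $\Capa_{\mathbf G_p,\,q/(q-p+1)}$. They also gave equivalent conditions in terms of Wolff's potential, and showed that every finite measure is admissible if $q<q_*$. Extensions to measure coefficients and to systems are found in \cite{PV2}, \cite{BNV}.

If the support of $\om$ reaches $\partial\Om$, then \eqref{PVcap} is sufficient but no longer necessary. For $p=2$ and smooth $\Om$ this case is well understood: the admissible measures form a convex cone, which is described by a weighted capacity or by an iterated Green potential (Baras and Pierre \cite{BP}, Kalton and Verbitsky \cite{KV}, Brezis and Cabr\'e \cite{BC}). For $p\ne2$ we know of no such result. Compact support is still assumed in the criteria of \cite{BNV} and, for a related Hessian equation, in the recent paper \cite{MW}.

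Our first goal is to determine how far this assumption can be dropped. We show that it can be replaced by the growth condition
\begin{equation}\label{growth}
\om(B_r(y))\le C\,r^{\sigma},\qquad y\in\partial\Om,\quad r>0.
\end{equation}
Under \eqref{growth}, a measure is admissible if and only if it satisfies \eqref{PVcap} uniformly on rescaled Whitney cubes. For $q=q_*$ condition \eqref{growth} only says that $\om$ is finite, so in that case the existence problem is solved with no restriction on $\om$.

One would like to remove \eqref{growth} for $q>q_*$ as well, by adapting the capacity to the boundary as in the linear case. We prove that this is impossible for every $p\neq2$, even in a ball. As soon as \eqref{growth} is relaxed by an unbounded factor, the admissible measures are no longer closed under addition, whereas every capacity condition is. The source of this phenomenon is the failure of Fatou's theorem for $p$-harmonic functions, discovered by Wolff \cite{W} and extended to $p<2$ by Lewis \cite{L1}. We use it in the form given by Llorente, Manfredi and Wu \cite{LMW}.

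Our second goal is to single out a canonical solution. Admissible measures may charge sets of zero $p$-capacity. For such data even the equation $-\Delta_pu=\mu$ has lacked a comparison principle, and the uniqueness of its renormalized solution has been an open problem since the work of Dal Maso, Murat, Orsina and Prignet \cite{DMOP}. Uniqueness is known if $\mu$ vanishes on sets of zero capacity \cite{BGO}, \cite{KX}, if $\mu$ is a point mass \cite{KiV}, and under additional assumptions on the difference of two solutions \cite{DMOP}. We refer to \cite[Sec.~3]{PV3} for a survey, and to \cite{BBEZ} for point masses in weighted and metric settings.

We prove the comparison principle for all nonnegative measures. As a consequence, the solutions in the existence theorems of \cite{PV1}, on $\RR^n$ as well as on bounded domains, can be chosen below every supersolution. It also follows that $-\Delta_pu=\mu$ has a minimal nonnegative solution on $\RR^n$ whenever it has a nonnegative solution, which answers a question raised in \cite[Sec.~3]{PV3}.

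The comparison principle is proved by combining two known devices. We test the two equations with functions of the quotient of the solutions, as in the uniqueness argument of D\'iaz and Sa\'a \cite{DS}. These functions cannot be integrated against a singular measure, so we first smooth them on the set where the solutions are large, by a Whitney extension of the kind used for Lipschitz truncations \cite{AF}, \cite{L2}. The weak Harnack inequality controls the resulting error. The existence theorem rests on a lower bound for the flux of a solution through $\partial\Om$. This bound refines an estimate familiar from \cite{EL}, \cite{KZ}, in that a small exceptional set may be discarded.

Some questions remain. For $q>q_*$, $p\ne2$ and data violating \eqref{growth}, the only exact criterion that we obtain is the convergence of the iterations in Theorem \ref{least}. We do not know whether the condition of \cite{BC}, \cite{KV}, written with the nonlinear solution operator, is a criterion in that case. Signed measures and the Hessian equations of \cite{PV1} are not treated here.

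\section{Main results}

Throughout, $1<p<n$. As in \cite{PV1}, $\A:\RR^n\times\RR^n\to\RR^n$ is a Carath\'eodory function such that, for a.e.\ $x$,
\begin{equation}\label{struct}
\begin{gathered}
\A(x,\xi)\cdot\xi\ge\alpha|\xi|^p,\qquad |\A(x,\xi)|\le\beta|\xi|^{p-1},\\
(\A(x,\xi_1)-\A(x,\xi_2))\cdot(\xi_1-\xi_2)>0\quad(\xi_1\ne\xi_2),\\
\A(x,\lambda\xi)=\lambda|\lambda|^{p-2}\A(x,\xi)\quad(\lambda\ne0).
\end{gathered}
\end{equation}
We usually omit the variable $x$. The classes of locally finite and of finite nonnegative measures on $\Om$ are denoted by $\mathcal M^+(\Om)$ and $\mathcal M_B^+(\Om)$. Measures are extended by zero to $\RR^n$, and a function $f$ is identified with $f\,dx$. We write $\mu[u]=-\dv\A(\nabla u)$ for the Riesz measure of an $\A$-superharmonic function $u$. By a \emph{supersolution} of
\begin{equation}\label{LE}
-\dv\A(x,\nabla u)=u^q+\ep\,\om\quad\text{in }\Om
\end{equation}
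we mean an $\A$-superharmonic $u\ge0$ with $\mu[u]\ge u^q+\ep\om$. Renormalized solutions always have zero boundary values.

For bounded $\Om$, let $\mathcal Q$ be a Whitney decomposition into disjoint dyadic cubes with $2^5\diam Q\le\dist(Q,\partial\Om)\le2^7\diam Q$, and let $\ell(Q)$ be the side length of $Q$. Set
$$[\om]=\sup_{Q\in\mathcal Q}\ \sup_{E\subset Q}\frac{\om(E)}{\ell(Q)^{\sigma}\Capa(\ell(Q)^{-1}E)},\qquad
\langle\om\rangle=\sup_{y\in\partial\Om,\ r>0}\frac{\om(B_r(y))}{r^{\sigma}},$$
where $E$ is compact and $0/0=0$. The complement of $\Om$ is \emph{uniformly $p$-thick} if
\begin{equation}\label{thick}
{\rm cap}_{1,p}\big(\overline B_r(y)\setminus\Om,\,B_{2r}(y)\big)\ge c_0\,r^{n-p},\qquad y\in\partial\Om,\quad r>0.
\end{equation}
Every bounded Lipschitz domain has this property.

\begin{theorem}\label{main}
Let $\Om$ be a bounded domain satisfying \eqref{thick}, let $q\ge q_*$, and let $\om\in\mathcal M_B^+(\Om)$ with $\langle\om\rangle<\infty$. The following are equivalent.

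{\rm(i)} For some $\ep>0$, equation \eqref{LE} has a nonnegative renormalized solution $u\in L^q(\Om)$.

{\rm(ii)} For some $\ep>0$, equation \eqref{LE} has a supersolution.

{\rm(iii)} $[\om]<\infty$.

\noindent Moreover, there are positive constants $C_0,C_1,C_2$, depending only on $n$, $p$, $q$, $\alpha$, $\beta$, $c_0$, with the following properties. If {\rm(ii)} holds with $\ep=1$, then $[\om]\le C_1$. If $[\om]+\langle\om\rangle\le C_0$, then {\rm(i)} holds with $\ep=1$ and
$$[u^q]+\langle u^q\rangle\le C_2\big([\om]+\langle\om\rangle\big)^{\frac q{p-1}}.$$
\end{theorem}

For $q=q_*$ we have $\langle\om\rangle=\om(\Om)$, which gives the following.

\begin{corollary}\label{critical}
If $\Om$ is a bounded domain satisfying \eqref{thick} and $q=q_*$, then an arbitrary $\om\in\mathcal M_B^+(\Om)$ is admissible if and only if $[\om]<\infty$.
\end{corollary}

\begin{remark}{\rm
A compactly supported $\om$ satisfies $\langle\om\rangle<\infty$, and for such $\om$ condition (iii) is \eqref{PVcap}. For other measures the theorem goes beyond the sufficiency of \eqref{PVcap}. Since $|E|\le\Capa(E)$, every $f$ with $0\le f\le C\dist(\cdot,\partial\Om)^{-\tau q}$ and $\langle f\rangle<\infty$ is admissible. For instance, let $q=q_*$ and take distinct cubes $Q_j\in\mathcal Q$ with $\ell(Q_j)\le\exp(-2^j)$. Then $\sum j^{-2}|Q_j|^{-1}\chi_{Q_j}$ is admissible, but it violates \eqref{PVcap}, because $\Capa(Q_j)$ decays exponentially in $j$.
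}\end{remark}

The next theorem shows that the hypothesis $\langle\om\rangle<\infty$ is sharp.

\begin{theorem}\label{counter}
Let $p\ne2$, $q>q_*$, and let $\Om$ be a bounded $C^1$ domain. Let $\phi:(0,1]\to[1,\infty)$ satisfy $\phi(r)\to\infty$ as $r\to0$. Then there are nonnegative functions $f_1,\dots,f_N\in C(\Om)$, where $N=N(p)$, with the following properties.

{\rm(i)} For each $i$, the equation $-\Delta_pu=u^q+f_i$ has a nonnegative renormalized solution.

{\rm(ii)} If $f=f_1+\dots+f_N$, the equation $-\Delta_pu=u^q+\ep f$ has no supersolution in $\Om$ for any $\ep>0$.

{\rm(iii)} $f\in L^a(\Om)$ for all $a<\frac{n(q-p+1)}{pq}$, and
\begin{equation}\label{gauge}
\int_{B_r(x)}f\,dy\le r^\sigma\phi(r),\qquad x\in\RR^n,\quad 0<r\le1.
\end{equation}
\end{theorem}

\begin{corollary}\label{nocap}
In the setting of Theorem \ref{counter}, there are two admissible functions whose sum obeys \eqref{gauge} and is not admissible. Hence there is no set function $\mathcal C$ such that, among the data obeying \eqref{gauge}, admissibility is equivalent to a condition $\om(E)\le C\,\mathcal C(E)$.
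\end{corollary}

For the remaining results we assume that $\A$ is \emph{uniformly monotone}: for every compact $K\subset\Om$ and every $\eta>0$ there is $C_\eta$ such that, for a.e.\ $x\in K$,
\begin{equation}\label{UM}
|\xi_1-\xi_2|^p\le\eta(|\xi_1|^p+|\xi_2|^p)+C_\eta(\A(x,\xi_1)-\A(x,\xi_2))\cdot(\xi_1-\xi_2).
\end{equation}
By homogeneity and compactness, \eqref{UM} follows from \eqref{struct} whenever $\A$ is jointly continuous; in particular it holds for $\Delta_p$. For measurable coefficients it follows from the usual lower bound $c(|\xi_1|+|\xi_2|)^{p-2}|\xi_1-\xi_2|^2$ for the scalar product in \eqref{UM}.

\begin{theorem}\label{comp}
Assume \eqref{UM}. Let $v\ge0$ be $\A$-superharmonic in a domain $\Om\subset\RR^n$, and let $\mu\in\mathcal M^+(\Om)$ satisfy $\mu\le\mu[v]$.

{\rm(i)} If $u\ge0$ is $\A$-superharmonic, $\mu[u]=\mu$, and $u\le v$ outside a compact subset of $\Om$, then $u\le v$ in $\Om$.

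{\rm(ii)} If $\Om$ is bounded, $\mu$ is finite, and $u$ is a renormalized solution of $-\dv\A(x,\nabla u)=\mu$, then $u\le v$. In particular, the renormalized solution is unique for every $\mu\in\mathcal M_B^+(\Om)$.

{\rm(iii)} Among the nonnegative $\A$-superharmonic functions whose Riesz measure is at least $\mu$ there is a least one, $\G\mu$, and $\mu[\G\mu]=\mu$.
\end{theorem}

Thus $\G$ is monotone, and in case (ii) $\G\mu$ is the renormalized solution.

\begin{theorem}\label{least}
Assume \eqref{UM}. Let $\Om\subset\RR^n$ be any domain, $q>p-1$, and $0\ne\om\in\mathcal M^+(\Om)$. If \eqref{LE} has a supersolution for some $\ep>0$, then the set of such $\ep$ is an interval $(0,\ep^*]$ with $\ep^*<\infty$. For $0<\ep\le\ep^*$ the iterations
$$u_0=0,\qquad u_{j+1}=\G(u_j^q+\ep\om)$$
increase to a solution $u$ of \eqref{LE} which lies below every supersolution.

If $\Om=\RR^n$, then $\inf u=0$. If $\Om$ is bounded, $\om$ is finite, and some supersolution belongs to $L^q(\Om)$, then $u$ is a renormalized solution.
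\end{theorem}

On $\RR^n$ the two-sided estimate of \cite[Theorem 2.3]{PV1} therefore holds for the least solution. In a bounded domain the situation is different.

\begin{corollary}\label{nopot}
Let $p\ne2$, let $\Om$ be a bounded $C^1$ domain, and let $\G$ correspond to $\Delta_p$. There is no constant $K$ such that
$$\G(\mu_1+\mu_2)\le K(\G\mu_1+\G\mu_2)\qquad\text{for all }\mu_1,\mu_2\in\mathcal M_B^+(\Om).$$
Hence no potential which, like Wolff's, satisfies such an inequality can be comparable to $\G\mu$ throughout $\Om$ for all $\mu$.
\end{corollary}

\section{$\A$-superharmonic functions and renormalized solutions}

In this section we collect the known facts that will be used. Numbered references to \cite{PV1} are to its arXiv version of January 2005. We write $T_ku=\min\{u,k\}$ and
$$\W^r\mu(x)=\int_0^r\Big[\frac{\mu(B_t(x))}{t^{n-p}}\Big]^{\frac1{p-1}}\frac{dt}t,\qquad \W=\W^\infty.$$

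Let $u\ge0$ be $\A$-superharmonic in $\Om$. Then $u$ is lower semicontinuous and equals its essential lower limit at every point, so inequalities between such functions that hold a.e.\ hold everywhere. Each $T_ku$ is a weak supersolution in $W^{1,p}_{\rm loc}(\Om)$. The gradient $Du=\lim_k\nabla T_ku$ satisfies $|Du|^{p-1}\in L^1_{\rm loc}(\Om)$, and $\int\varphi\,d\mu[u]=\int\A(Du)\cdot\nabla\varphi\,dx$ for $\varphi\in C_0^\infty(\Om)$. The weak Harnack inequality reads
\begin{equation}\label{harnack}
\frac1{|B|}\int_Bu^\gamma dx\le C\inf_Bu^\gamma,\qquad 2B\subset\Om,\quad 0<\gamma<q_*.
\end{equation}
See \cite[Chapters 3 and 7]{HKM} for these facts. By Kilpel\"ainen and Mal\'y \cite{KM}, if $B_{3r}(x)\subset\Om$, then
\begin{equation}\label{KM}
c\,\W^r\mu[u](x)\le u(x)\le C\inf_{B_r(x)}u+C\,\W^{2r}\mu[u](x).
\end{equation}
An increasing limit of nonnegative $\A$-superharmonic functions, if finite somewhere, is $\A$-superharmonic, and the Riesz measures converge weakly \cite{TW}.

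Testing the supersolution $T_ku$ with $(k-T_ku)\zeta$, where $\zeta$ is a cutoff function, gives $\int_{\Om'}|\nabla T_ku|^p\,dx\le Ck$ for $\Om'\Subset\Om$ and all $k>0$. Summing over dyadic levels, we obtain
\begin{equation}\label{energy}
\int_{\Om'}\frac{|Du|^p}{\max\{u,M\}^{a}}\,dx\le C\,M^{1-a},\qquad a>1,\quad M>0,
\end{equation}
with $C$ independent of $M$.

Now let $\Om$ be bounded and $\mu\in\mathcal M_B^+(\Om)$. By \cite{DMOP} there is a renormalized solution $u$ with datum $\mu$. We identify it with its $\A$-superharmonic representative, for which $u\ge0$ and $\mu[u]=\mu$ (see \cite[Sec.~6]{PV1}). We have $T_ku\in W_0^{1,p}(\Om)$ and $|Du|^{p-1}\in L^1(\Om)$. The definition \cite[Definition 6.1]{PV1} implies that
\begin{equation}\label{renorm}
\int_\Om\A(Du)\cdot\nabla\big(\varphi\,\Phi(u)\big)\,dx\le(\sup\Phi)\int_\Om\varphi\,d\mu
\end{equation}
whenever $\varphi\ge0$ is Lipschitz and $\Phi$ is Lipschitz, nondecreasing, constant near infinity, and $\Phi(0)=0$. In particular, $\alpha\int_\Om|\nabla T_ku|^pdx\le k\mu(\Om)$.

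We shall need a monotone selection of solutions which does not rely on \eqref{UM}; the idea is taken from the published version of \cite{PV1}.

\begin{lemma}\label{select}
If $u$ is a renormalized solution with datum $\mu\in\mathcal M_B^+(\Om)$ and $0\le f\in L^1(\Om)$, then there is a renormalized solution $v\ge u$ with datum $\mu+f$.
\end{lemma}

\begin{proof}
Let $\mu_0$ and $\mu_s$ be the parts of $\mu$ which are continuous and singular with respect to the $p$-capacity. By \cite[Remark 6.4]{PV1}, $T_ku$ solves the Dirichlet problem with datum $\mu_k=\mu_0-\chi_{\{u\ge k\}}\mu_0+\lambda_k\in W^{-1,p'}(\Om)$, where $\lambda_k\to\mu_s$ and $\chi_{\{u\ge k\}}\mu_0\to0$ narrowly. The solution $v_k\in W_0^{1,p}(\Om)$ with datum $\mu_k+T_kf$ satisfies $v_k\ge T_ku$. By the stability theorem \cite[Theorem 3.4]{DMOP}, a subsequence of $v_k$ converges a.e.\ to the required $v$.
\end{proof}

Finally, we quote the following results of Phuc and Verbitsky.

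\begin{theorem}[{\cite[Theorems 2.1, 2.10, 6.11, Proposition 5.1]{PV1}}]\label{PV}
Let $\Om$ be bounded and $q>p-1$.

{\rm(a)} A renormalized solution with datum $\mu\in\mathcal M_B^+(\Om)$ satisfies $u\le C\,\W\mu$, where $C=C(n,p,\alpha,\beta)$.

{\rm(b)} A compactly supported measure satisfying \eqref{PVcap} is admissible.

{\rm(c)} If $u\ge0$ is $\A$-superharmonic and $\mu[u]\ge u^q$, then $\mu[u](E)\le C\Capa(E)$ for compact $E\subset Q\in\mathcal Q$, where $C=C(n,p,q,\alpha,\beta,\ell(Q))$.

{\rm(d)} For $\lambda\in\mathcal M^+(\RR^n)$ and $\rho<\infty$,
$$\int_{\RR^n}(\W^\rho\lambda)^q\,dx\le C(n,p,q,\rho)\int_{\RR^n}(\mathbf G_p\lambda)^{\frac q{p-1}}dx.$$
\end{theorem}

The dilation $u\mapsto\ell^\tau u(\ell\,\cdot)$ preserves the inequality $\mu[u]\ge u^q$ and the constants $\alpha,\beta$. Hence (c) gives
\begin{equation}\label{nec}
[\,\mu[u]\,]\le C_1(n,p,q,\alpha,\beta).
\end{equation}
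Applied in the ball $2B$, it also shows that for any domain $\Om$
\begin{equation}\label{apriori}
\int_Bu^q\,dx\le\mu[u](B)\le C(B),\qquad 2B\subset\Om,
\end{equation}
where $C(B)$ does not depend on $u$.

\section{The comparison principle}

Throughout this section we assume \eqref{UM}. Fix $a>1$ so that $\gamma=a(p-1)<q_*$.

We start with a remark on weights. Let $w$ be a sum of finitely many positive $\A$-superharmonic functions, raised to the power $\gamma$. By \eqref{harnack},
\begin{equation}\label{A1}
\frac1{|B|}\int_Bw\,dx\le C\inf_Bw,\qquad 2B\subset\Om.
\end{equation}
If $\eta_\rho$ is a standard even mollifier and $h$ has compact support in $\Om$, then for small $\rho$
$$\int|h*\eta_\rho|^pw\,dx\le\int|h|^p(w*\eta_\rho)\,dx\le C\int|h|^pw\,dx.$$
By the density of continuous functions it follows that
\begin{equation}\label{moll}
h*\eta_\rho\to h\ \text{ in }L^p(w)\quad\text{for compactly supported }h\in L^p(w).
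\end{equation}

The main step is an inequality of Kato type for the quotient of two functions. Let $U,V$ be $\A$-superharmonic and bounded below by a positive constant. Put
$$t=\frac UV,\qquad f=\min\{(t-1)_+,1\},\qquad g=\frac{(1+f)^p-1}p.$$
Then $0\le f\le g\le2^p$. By \eqref{energy}, $\log U$ and $\log V$ belong to $W^{1,p}_{\rm loc}(\Om)$. Hence so do $f$ and $g$, which are Lipschitz functions of $\log t$, and
$$\nabla f=\chi_{\{1<t<2\}}\,V^{-1}(DU-t\,DV),\qquad \nabla g=t^{p-1}\nabla f.$$
Define $X=f\A(DU)-g\A(DV)$ and $e=\A(DU)\cdot\nabla f-\A(DV)\cdot\nabla g$. By the homogeneity of $\A$,
$$e=\chi_{\{1<t<2\}}\,V^{-1}\big(\A(DU)-\A(t\,DV)\big)\cdot(DU-t\,DV)\ge0.$$
In particular, if $e=0$ a.e., then $\nabla f=0$ a.e., and $f$ is constant.

\begin{lemma}\label{kato}
If $\mu[U]\le\mu[V]$, then
\begin{equation}\label{K}
\int_\Om\zeta e\,dx\le-\int_\Om X\cdot\nabla\zeta\,dx\qquad\text{for all }0\le\zeta\in C_0^\infty(\Om).
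\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\zeta\le1$. Choose an open set $\Om'\Subset\Om$ containing the support of $\zeta$. Let $\varphi=\zeta f$ and $\psi=\zeta g$, so that $0\le\varphi\le\psi$ and
\begin{equation}\label{ident}
\A(DU)\cdot\nabla\varphi-\A(DV)\cdot\nabla\psi=\zeta e+X\cdot\nabla\zeta.
\end{equation}
Let $Z=U+V$ and, for large $M$, consider the open set $O=\{x\in\Om':Z(x)>M\}$. Since $Z^\gamma\in L^1(\Om')$ and $\gamma>p-1$, we have
\begin{equation}\label{small}
M^{p-1}|O|\to0\qquad\text{as }M\to\infty.
\end{equation}
Constants in this proof do not depend on $M$.

\smallskip
\emph{Step 1: smoothing on $O$.} Let $\{P\}$ be a Whitney decomposition of $O$, and let $\phi_P\in C_0^\infty(P^*)$, $P^*=\frac98P$, be an associated partition of unity with $|\nabla\phi_P|\le C/\ell(P)$ (see \cite[Chapter VI]{St}). For $h\in W^{1,p}(\RR^n)$ set
$$Sh=h+\sum_P\phi_P\,(h_{P^*}-h),$$
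where $h_{P^*}$ is the mean of $h$ over $P^*$. By Poincar\'e's inequality the series converges in $W^{1,p}(\RR^n)$. Thus $Sh=h$ and $\nabla Sh=\nabla h$ a.e.\ outside $O$, while $Sh=\sum\phi_Ph_{P^*}$ on $O$. In particular, $S$ preserves order. Poincar\'e's inequality also gives
$$\sup_P|\nabla Sh|^p\le\frac C{|P|}\int_{\tilde P}|\nabla h|^p\,dx,$$
where the $\tilde P\subset O$ are fixed dilates of the cubes $P$ and have bounded overlap.

By \eqref{small} the cubes $P$ are uniformly small when $M$ is large. Hence $S\varphi$ and $S\psi$ have compact support in $\Om'$. Moreover, each cube $P$ on which $S\psi\not\equiv0$ lies in a ball $B$ of radius $C\ell(P)$ such that $2B\subset\Om'$ and $B$ contains a point outside $O$. At that point $Z\le M$, so \eqref{A1} yields $\int_PZ^\gamma dx\le CM^\gamma|P|$. Summing over $P$, we get
\begin{equation}\label{weighted}
\int_O|\nabla Sh|^pZ^\gamma\,dx\le CM^\gamma\int_O|\nabla h|^p\,dx,\qquad h=\varphi,\ \psi.
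\end{equation}

\emph{Step 2: testing.} Since $Z\le M$ on $\Om'\setminus O$, \eqref{weighted} shows that $\nabla S\varphi$ and $\nabla S\psi$ belong to $L^p(Z^\gamma)$. By \eqref{energy}, $\A(DU)$ and $\A(DV)$ belong to the dual space $L^{p'}(\Om';Z^{-a})$. The mollifications of $S\varphi$ and $S\psi$ satisfy
$$\int(S\varphi)*\eta_\rho\,d\mu[U]\le\int(S\psi)*\eta_\rho\,d\mu[V].$$
Letting $\rho\to0$ and using \eqref{moll}, we obtain
$$\int_{\Om'}\A(DU)\cdot\nabla S\varphi\,dx\le\int_{\Om'}\A(DV)\cdot\nabla S\psi\,dx.$$
On $\Om'\setminus O$ we use \eqref{ident}. On $O$, H\"older's inequality, \eqref{energy} and \eqref{weighted} give
\begin{align*}
\int_O|\A(DU)||\nabla S\varphi|\,dx&\le C\big(M^{1-a}\big)^{\frac{p-1}p}\Big(M^{\gamma}\int_O|\nabla\varphi|^pdx\Big)^{\frac1p}\\
&=C\Big(M^{p-1}\int_O|\nabla\varphi|^pdx\Big)^{\frac1p},
\end{align*}
and likewise for $V$ and $\psi$. Therefore
\begin{equation}\label{Theta}
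\int_{\Om'\setminus O}(\zeta e+X\cdot\nabla\zeta)\,dx\le C\,\Theta(M)^{\frac1p},
\end{equation}
where $\Theta(M)=M^{p-1}\int_O(|\nabla\varphi|^p+|\nabla\psi|^p)\,dx$.

\smallskip
\emph{Step 3: the error tends to zero.} On $\{1<t<2\}$ we have $Z\le3V$. Hence
\begin{equation}\label{Theta2}
\Theta(M)\le CM^{p-1}|O|+CM^{p-1}\int_{O\cap\{1<t<2\}}\zeta\,\frac{|DU-t\,DV|^p}{Z^p}\,dx.
\end{equation}
By \eqref{energy} with the exponent $p$,
\begin{equation}\label{logen}
M^{p-1}\int_O(|DU|^p+|DV|^p)Z^{-p}\,dx\le C.
\end{equation}
Thus $\Theta(M)$ is bounded. Since $X\in L^1(\Om')$, letting $M\to\infty$ in \eqref{Theta} shows that $\zeta e\in L^1(\Om')$.

Now apply \eqref{UM} with $\xi_1=DU$ and $\xi_2=t\,DV$ in \eqref{Theta2}. Using \eqref{logen} and the bound $M^{p-1}VZ^{-p}\le1$ on $O$, we get
$$\Theta(M)\le CM^{p-1}|O|+C\eta+C\,C_\eta\int_O\zeta e\,dx.$$
The first and last terms tend to zero as $M\to\infty$, and $\eta>0$ is arbitrary. Hence $\Theta(M)\to0$, and \eqref{K} follows from \eqref{Theta}.
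\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
(i) Take $U=u+1$ and $V=v+1$. Then $f$, $X$ and $e$ vanish a.e.\ outside a compact set. Choosing $\zeta=1$ near this set in \eqref{K}, we find that $e=0$. Hence $f=0$, that is, $u\le v$.

(ii) Fix $c>0$ and take $U=u+c$, $V=v+2c$. Then $X=0$ a.e.\ outside $\{u>v+c\}$. We claim that
\begin{equation}\label{Xglobal}
\int_{\{u<k\}}|X|^{p'}dx\le Ck,\qquad k>0.
\end{equation}
Choose $\varphi_j\in C_0^\infty(\Om)$ with $0\le\varphi_j\le k$ and $\varphi_j\to T_ku$ in $W^{1,p}(\Om)$ and a.e. Testing the supersolution $T_kv$ with $(\varphi_j-T_kv)_+$ gives
$$\int_{\{\varphi_j>v\}}|Dv|^pdx\le(\beta/\alpha)^p\int_\Om|\nabla\varphi_j|^pdx.$$
By Fatou's lemma, $\int_{\{v<u<k\}}|Dv|^pdx\le C\int_\Om|\nabla T_ku|^pdx\le Ck$. This proves \eqref{Xglobal}.

It follows that $X\in L^{p'}(\Om;U^{-a})$. By \eqref{moll} and Fatou's lemma, \eqref{K} therefore extends to all nonnegative, compactly supported test functions in $W^{1,p}(\Om)$ whose gradient lies in $L^p(U^\gamma)$.

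Let $\zeta\in C_0^\infty(\Om)$, $0\le\zeta\le1$, and let $h=\min\{1,(2-u/L)_+\}$ with $L>0$. Choose $\chi_j\in C_0^\infty(\Om)$ with $0\le\chi_j\le1$ and $\chi_j\to\chi=T_c(u)/c$ in $W^{1,p}(\Om)$ and a.e. Since $\nabla h$ vanishes where $u\ge2L$, we may use the test function $\zeta+(1-\zeta)h\chi_j\ge\zeta$. Its gradient is
$$(1-h\chi_j)\nabla\zeta+(1-\zeta)\chi_j\nabla h+(1-\zeta)h\nabla\chi_j.$$
We have $hX\in L^{p'}(\Om)$ by \eqref{Xglobal}. Also $\chi=1$ and $\nabla\chi=0$ a.e.\ on $\{X\ne0\}$. Letting $j\to\infty$, and then using H\"older's inequality and \eqref{Xglobal}, we obtain
\begin{align*}
\int_\Om\zeta e\,dx&\le\int_{\{u>L\}}|X||\nabla\zeta|\,dx+\frac1L\int_{\{L<u<2L\}}(1-\zeta)|X||Du|\,dx\\
&\le\int_{\{u>L\}}|X||\nabla\zeta|\,dx+C\Big(\frac1L\int_{\{L<u<2L\}}(1-\zeta)|Du|^pdx\Big)^{\frac1p}.
\end{align*}
By \eqref{renorm} with $\varphi=1-\zeta$ and $\Phi(u)=1-h$,
$$\frac\alpha L\int_{\{L<u<2L\}}(1-\zeta)|Du|^pdx\le\int_\Om(1-\zeta)\,d\mu+\beta\int_{\{u>L\}}|Du|^{p-1}|\nabla\zeta|\,dx.$$
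Letting $L\to\infty$, we arrive at
$$\int_\Om\zeta e\,dx\le C\Big(\int_\Om(1-\zeta)\,d\mu\Big)^{\frac1p},$$
with $C$ independent of $\zeta$. As $\zeta\uparrow1$ this gives $e=0$, so $f$ is constant. If the constant were positive, then $u>c$ a.e., which contradicts $T_cu\in W_0^{1,p}(\Om)$. Thus $f=0$, that is, $u\le v+c$. Finally, let $c\to0$.

(iii) Exhaust $\Om$ by domains $\Om_j\Subset\Om$, and let $u_j$ be the renormalized solution in $\Om_j$ with datum $\mu$. By (ii), $u_j\le u_{j+1}\le v$ in $\Om_j$. The limit $\G\mu$ is $\A$-superharmonic and has Riesz measure $\mu$. It does not depend on $v$, and it lies below $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{least}]
Let $v$ be a supersolution. By induction, $u_j$ is well defined and $u_j\le u_{j+1}\le v$. The limit $u\le v$ solves \eqref{LE}, by the weak convergence of Riesz measures. Since $u_j\le\G(u^q+\ep\om)\le u$ for all $j$, we have $u=\G(u^q+\ep\om)$. If $\Om=\RR^n$, minimality gives $u\le u-\inf u$, so $\inf u=0$. If $\Om$ is bounded and $u^q+\ep\om$ is finite, then $u$ is the renormalized solution with this datum.

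A supersolution for one $\ep$ is a supersolution for all smaller ones, and \eqref{apriori} shows that $\ep$ is bounded above. As $\ep$ increases to its supremum $\ep^*$, the least solutions increase, and by \eqref{apriori} they remain bounded in $L^q_{\rm loc}(\Om)$. Their limit solves \eqref{LE} with $\ep=\ep^*$.
\end{proof}

\section{The Dirichlet problem with data up to the boundary}

In this section $\Om$ is a bounded domain satisfying \eqref{thick}, and $q\ge q_*$, so that $0\le\sigma<n-p$. Condition \eqref{UM} is not needed. Constants depend only on $n,p,q,\alpha,\beta,c_0$. We put $s=q/(p-1)>1$ and $\|\mu\|_*=[\mu]+\langle\mu\rangle$. Theorem \ref{main} will follow from the next estimate.

\begin{proposition}\label{key}
If $u$ is a renormalized solution with datum $\mu\in\mathcal M_B^+(\Om)$, then $\|u^q\|_*\le C\|\mu\|_*^s$.
\end{proposition}

By homogeneity we may assume that $\|\mu\|_*=1$. We extend $u$ by zero outside $\Om$. Observe that
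\begin{equation}\label{frost}
\mu(B_r(x))\le Cr^\sigma\qquad\text{for all balls}.
\end{equation}
Indeed, if $\dist(x,\partial\Om)\le4r$, this follows from $\langle\mu\rangle\le1$. Otherwise $B_r(x)$ meets a bounded number of Whitney cubes, each of side length at least $cr$, and we use $[\mu]\le1$ together with $\Capa(B_\rho)\le C\rho^\sigma$ for bounded $\rho$ (see \cite[Sec.~5.1]{AH}).

Let $m_Q=\inf_Qu$. By \eqref{KM},
\begin{equation}\label{split}
u\le Cm_Q+C\,\W^{2\diam Q}\mu\qquad\text{on }Q\in\mathcal Q.
\end{equation}
The second term is local. To control the first, we use the flux of $u$ through the boundary. By \eqref{renorm}, the measures
$$d\nu_k=k^{-1}\chi_{\{u<k\}}\,\A(Du)\cdot Du\,dx$$
have mass at most $\mu(\Om)$. Let $\nu$ be their weak limit in $\RR^n$ along a sequence $k\to0$.

\begin{lemma}\label{upper}
We have $m_Q\le C\ell(Q)^{-\tau}$ for $Q\in\mathcal Q$, and $\nu(B_r(x))\le Cr^\sigma$ for all balls.
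\end{lemma}

\begin{proof}
Fix $\theta>0$ with $\gamma=(1+\theta)(p-1)<q$, and let $B=B_r(x)$. By \eqref{frost}, $\mu(B_t(y))t^{p-n}\le Ct^{-\tau(p-1)}$. Hence the part of $\W\mu$ coming from $t\ge r$ is at most $Cr^{-\tau}$. For $t\le2r$, the same bound and Fubini's theorem give
\begin{align*}
\int_B\Big[\frac{\mu(B_t(y))}{t^{n-p}}\Big]^{\frac\gamma{p-1}}dy&\le Ct^{-\tau(\gamma-p+1)}\,t^{p-n}\int_B\mu(B_t(y))\,dy\\
&\le Ct^{\tau(q-\gamma)}r^\sigma.
\end{align*}
The right-hand side decays geometrically along dyadic values of $t$. Summing over these values and using Theorem \ref{PV}(a), we get
\begin{equation}\label{Lgamma}
\int_Bu^\gamma dy\le Cr^{n-\tau\gamma}.
\end{equation}
This proves the first assertion.

Let $\zeta\in C_0^\infty(2B)$ with $0\le\zeta\le1$, $\zeta=1$ on $B$, and $|\nabla\zeta|\le C/r$. Put $\Psi(t)=1-(1+r^\tau t)^{-\theta}$. We apply \eqref{renorm} with $\varphi=\zeta^p$ and $\Phi=T_k/k+\Psi\circ T_L$, and let $L\to\infty$. This gives
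$$\int\zeta^pd\nu_k+\alpha\int\zeta^p\Psi'(u)|Du|^pdy\le2\mu(2B)+C\int\zeta^{p-1}|\nabla\zeta||Du|^{p-1}dy<\infty.$$
By Young's inequality and \eqref{Lgamma},
$$\int\zeta^pd\nu_k\le2\mu(2B)+Cr^{-p-\tau(p-1)}\int_{2B}(1+r^\tau u)^\gamma dy\le Cr^\sigma.$$
It remains to let $k\to0$.
\end{proof}

For $Q\in\mathcal Q$, let $B_Q\supset Q$ be the ball of radius $2^8\diam Q$ centered at a point of $\partial\Om$ nearest to $Q$.

\begin{lemma}\label{flux}
There are $c,\ep_0>0$ with the following property. If $Q\in\mathcal Q$, and $B_1,\dots,B_J$ $(J\ge0)$ are balls whose radii satisfy $\sum\rho_i^{n-p}\le\ep_0\ell(Q)^{n-p}$, then
$$\nu\Big(2B_Q\setminus\bigcup_iB_i\Big)\ge c\,m_Q^{p-1}\ell(Q)^{n-p}.$$
\end{lemma}

\begin{proof}
Write $\ell=\ell(Q)$ and $m=m_Q$; we may assume that $m>0$. Taking the maximum of standard cutoff functions, we find a Lipschitz function $0\le\zeta_1\le1$ which equals $1$ on $\bigcup B_i$, vanishes outside $\bigcup2B_i$, and satisfies $\int|\nabla\zeta_1|^pdx\le C\ep_0\ell^{n-p}$. If $\ep_0$ is small, $\zeta_1$ vanishes on at least half of $Q$. Let $\zeta=\zeta_0(1-\zeta_1)$, where $\zeta_0\in C_0^\infty(2B_Q)$ is a standard cutoff function equal to $1$ on $B_Q$. Then $\int|\nabla\zeta|^pdx\le C\ell^{n-p}$.

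For $0<\eta<1$ put
$$w=T_mu,\qquad\psi=\log\Big(1+\frac w{\eta m}\Big),\qquad\Lambda=\log\Big(1+\frac1\eta\Big).$$
Then $\psi\in W_0^{1,p}(\Om)$, $0\le\psi\le\Lambda$, and $\psi=\Lambda$ on $Q$. For $k<m$ we test the supersolution $w$ with the nonnegative function $\zeta^p(w+\eta m)^{1-p}\,T_k(u)/k\in W_0^{1,p}(\Om)$. We obtain
\begin{align*}
(p-1)\alpha\int\frac{T_ku}k\,\zeta^p|\nabla\psi|^pdx\le{}&p\beta\int\frac{T_ku}k\,\zeta^{p-1}|\nabla\psi|^{p-1}|\nabla\zeta|\,dx\\
&+(\eta m)^{1-p}\int\zeta^pd\nu_k.
\end{align*}
Using Young's inequality and letting $k\to0$, we get
\begin{equation}\label{logest}
\int\zeta^p|\nabla\psi|^pdx\le C\ell^{n-p}+C(\eta m)^{1-p}\int\zeta^pd\nu.
\end{equation}

By \eqref{thick} and Maz'ya's inequality \cite[Sec.~14.1]{M}, every $h\in W_0^{1,p}(\Om)$ satisfies $\int_{B_Q}|h|^pdx\le C\ell^p\int_{B_Q}|\nabla h|^pdx$. For $h=(1-\zeta_1)\psi$ this yields
$$\Lambda^p\ell^{n-p}\le C\int\zeta^p|\nabla\psi|^pdx+C\ep_0\Lambda^p\ell^{n-p}.$$
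We fix $\ep_0$ so that the last term can be absorbed. We then fix $\eta$ so small that the term $C\ell^{n-p}$ in \eqref{logest} can be absorbed as well. It follows that $\int\zeta^pd\nu\ge c\,m^{p-1}\ell^{n-p}$.
\end{proof}

\begin{lemma}\label{pack}
For $y\in\partial\Om$ and $r>0$,
$$\sum_{Q\cap B_r(y)\ne\emptyset}m_Q^q|Q|\le Cr^\sigma.$$
\end{lemma}

\begin{proof}
By Lemma \ref{upper}, the cubes with $m_Q>0$ fall into classes $\mathcal F_j$, $j\ge0$, on which $m_Q$ is comparable to $2^{-j}\ell(Q)^{-\tau}$. For $Q\in\mathcal F_j$, the lower bound in Lemma \ref{flux} is comparable to $2^{-j(p-1)}\ell(Q)^\sigma$.

Balls $2B_Q$ of equal radius have bounded overlap. Hence Lemma \ref{flux} with $J=0$ and Lemma \ref{upper} imply the following. Given $Q\in\mathcal Q$ and $\ell'\le\ell(Q)$, the number of cubes $Q'\in\mathcal F_j$ of side length $\ell'$ such that $2B_{Q'}$ meets $2B_Q$ is at most
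\begin{equation}\label{count}
C\,2^{j(p-1)}\big(\ell(Q)/\ell'\big)^\sigma.
\end{equation}

Let $b$ be a positive integer. Let $\mathcal F\subset\mathcal F_j$ be a finite family of cubes meeting $B_r(y)$ for which the integers $\log_2\ell(Q)$ are congruent modulo $b$. For $Q\in\mathcal F$ set
$$S_Q=2B_Q\setminus\bigcup\{2B_{Q'}:Q'\in\mathcal F,\ \ell(Q')<\ell(Q)\}.$$
By \eqref{count}, the radii $\rho_i$ of the removed balls which meet $2B_Q$ satisfy
$$\sum\rho_i^{n-p}\le C\,2^{j(p-1)}\ell(Q)^{n-p}\sum_{l\ge1}2^{-lb(n-p-\sigma)}.$$
Since $\sigma<n-p$, this is at most $\ep_0\ell(Q)^{n-p}$ for a suitable $b\le C(1+j)$. Lemma \ref{flux} then gives $\nu(S_Q)\ge c\,2^{-j(p-1)}\ell(Q)^\sigma$.

Sets $S_Q$ belonging to different side lengths are disjoint, so the $S_Q$ have bounded overlap. They all lie in $B_{Cr}(y)$. By Lemma \ref{upper}, $\sum_{\mathcal F}\ell(Q)^\sigma\le C2^{j(p-1)}r^\sigma$. On $\mathcal F_j$ we have $m_Q^q|Q|\le C2^{-jq}\ell(Q)^\sigma$. Summing over the $b$ residue classes and then over $j$, we conclude that
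$$\sum_{Q\cap B_r(y)\ne\emptyset}m_Q^q|Q|\le Cr^\sigma\sum_{j\ge0}(1+j)\,2^{-j(q-p+1)}\le Cr^\sigma.\qedhere$$
\end{proof}

The local term in \eqref{split} is handled by a quantitative form of Theorem \ref{PV}. Let $\|\lambda\|$ denote the best constant in \eqref{PVcap} for a measure $\lambda$.

\begin{lemma}\label{local}
Let $R,\rho>0$. For measures $\lambda\ge0$ supported in $\overline B_R(0)$,
$$\int_{\RR^n}(\W^\rho\lambda)^qdx\le C\|\lambda\|^{s-1}\lambda(\RR^n),\qquad\|(\W^\rho\lambda)^q\|\le C\|\lambda\|^s,$$
where $C=C(n,p,q,R,\rho)$.
\end{lemma}

\begin{proof}
Note that $s'=q/(q-p+1)$. If $h\ge0$ and $\|h\|_{L^{s'}}=1$, then $\lambda(\{\mathbf G_ph>t\})\le\|\lambda\|t^{-s'}$ by the definition of capacity. Hence $\int\mathbf G_ph\,d\lambda\le C\|\lambda\|^{1/s'}\lambda(\RR^n)^{1/s}$. The first inequality follows by duality and Theorem \ref{PV}(d).

Suppose that $\|\lambda\|<\infty$. By Theorem \ref{PV}(b), $-\Delta_pv=v^q+\ep\lambda$ has a solution in $B_{R+4\rho}(0)$ for some $\ep>0$. By \eqref{KM}, $v\ge c\,\W^\rho(\ep\lambda)$ on $B_{R+\rho}(0)$, and outside this ball $\W^\rho\lambda=0$. Theorem \ref{PV}(c) now shows that $\|(\W^\rho\lambda)^q\|<\infty$.

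If the second inequality failed, there would be measures with $\|\lambda_j\|\le1$ and $\|(\W^\rho\lambda_j)^q\|\ge4^{js}$. Then $\lambda=\sum_{j\ge1}2^{-j}\lambda_j$ would satisfy $\|\lambda\|\le1$ and $\|(\W^\rho\lambda)^q\|\ge2^{js}$ for all $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $Q\in\mathcal Q$ have side length $\ell$ and center $x_Q$, and let $Q^\sharp=\{x:\dist(x,Q)\le2\diam Q\}$. Define
$$\lambda(E)=\ell^{-\sigma}\mu\big(Q^\sharp\cap(x_Q+\ell E)\big).$$
The set $Q^\sharp$ is covered by a bounded number of Whitney cubes of comparable size, and dilation by a bounded factor changes capacity by a bounded factor. Hence $\|\lambda\|\le C$. For $x_Q+\ell z\in Q$ we have
$$\W^{2\diam Q}\mu(x_Q+\ell z)=\ell^{-\tau}\,\W^{2\sqrt n}\lambda(z).$$
From \eqref{split}, Lemma \ref{local}, the bound $m_Q\le C\ell^{-\tau}$, and the inequality $|E|\le\Capa(E)$, we deduce that $[u^q]\le C$ and that
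$$\int_Qu^qdx\le Cm_Q^q|Q|+C\mu(Q^\sharp).$$
Now sum over the cubes which meet $B_r(y)$, $y\in\partial\Om$. The sets $Q^\sharp$ have bounded overlap and lie in $B_{2r}(y)$. Hence Lemma \ref{pack} gives $\langle u^q\rangle\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (i) implies (ii). The implication (ii)$\Rightarrow$(iii) and the bound $[\om]\le C_1$ follow from \eqref{nec}.

For (iii)$\Rightarrow$(i), after multiplying $\om$ by a small constant it suffices to treat the case $\|\om\|_*\le C_0$, $\ep=1$. Let $C$ be the constant in Proposition \ref{key}, and choose $C_0$ so that $C\,2^sC_0^{s-1}\le1$. Set $u_0=0$. Using Lemma \ref{select}, choose inductively a renormalized solution $u_{j+1}\ge u_j$ with datum $u_j^q+\om$. By Proposition \ref{key} and induction,
$$\|u_j^q\|_*\le C(2\|\om\|_*)^s\le\|\om\|_*.$$
In particular, $u_j$ is bounded in $L^q(\Om)$. Hence $u_j$ increases to a function $u$ which obeys the same estimate, and $u_j^q\to u^q$ in $L^1(\Om)$. By \cite[Theorem 3.4]{DMOP}, $u$ is a renormalized solution with datum $u^q+\om$.
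\end{proof}

\section{Admissible data with an inadmissible sum}

In this section the operator is $\Delta_p$, with $p\ne2$, and $q>q_*$. We write $x=(x',x_n)$, $H=\{x_n>0\}$, and $B^+=B_4(0)\cap H$. The following theorem is the only place where the assumption $p\ne2$ enters.

\begin{theorem}[\cite{LMW}]\label{LMW}
There are finitely many sets $E_1,\dots,E_N$ of $p$-harmonic measure zero in the upper half-plane whose union is $\RR$. That is, for each $i$ and each $\eta>0$ there is a $p$-superharmonic function $0\le v_i\le1$ in the half-plane with $v_i(0,1)<\eta$ and with limit $1$ at every point of $E_i$.
\end{theorem}

We regard $v_i$ as the $p$-superharmonic function $v_i(x_1,x_n)$ on $H$. As $\eta\to0$, inequality \eqref{harnack} shows that $v_i\to0$ locally in measure. Since $v_i\le1$, the norms $\|v_i\|_{L^p(B^+)}$ can be made arbitrarily small.

We first build data whose potentials are large on a whole disc when taken together, although each of them separately has almost no effect away from that disc.

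\begin{lemma}\label{cell}
There is $\theta=\theta(n,p)\in(0,1)$ with the following property. For every $M>0$ there are numbers $\kappa>0$ and $0<\delta<h<\frac18$, nonnegative functions $g_1,\dots,g_N\in C_c(B^+\cap B_{3/2}(0))$, and nonnegative functions $Z_1,\dots,Z_N\in C(\overline{B^+})\cap W^{1,p}(B^+)$ such that:

{\rm(a)} $-\Delta_pZ_i=g_i+\kappa$ in $B^+$, $Z_i=1$ where $|x|=4$, and $Z_i\le\theta$ where $|x|=\frac52$;

{\rm(b)} if $u\ge0$ is $p$-superharmonic in $B^+\cap\{x_n>\delta\}$ and $\mu[u]\ge\sum g_i$, then $u\ge M$ on the disc $\Sigma=\{|x'|\le1,\ x_n=h\}$.
\end{lemma}

\begin{proof}
Take $v_i$ as above, with $\|v_i\|_{L^p(B^+)}$ small. Each point of $[-1,1]\times\{0\}$ has a neighborhood in the half-plane on which some $v_i$ exceeds $\frac12$. By compactness there is $h<\frac18$ such that the open sets
$$O_i=\{v_i>\tfrac12\}\cap B^+\cap B_{3/2}(0)$$
cover $\Sigma$. Choose $\psi_i\in C_c(O_i)$ with $0\le\psi_i\le3M$ and $\max_i\psi_i=3M$ on $\Sigma$. For large $m$, let $z_i\in W_0^{1,p}(B^+)$ solve the monotone equation
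$$-\Delta_pz_i=m(\psi_i-z_i)_+=:g_i.$$
Then $z_i\ge0$, so $g_i$ is bounded, $z_i\in C(\overline{B^+})$, and $g_i\in C_c(O_i)$. The function $z_i$ is $p$-harmonic on $\{z_i>\psi_i\}$, and $\psi_i\le6Mv_i$. Comparison on this set gives $z_i\le6Mv_i$.

Choose $\rho>0$ so that $\psi_i\ge\frac52M$ on $B_\rho(x_0)$ whenever $\psi_i(x_0)=3M$. The function $w=2M(1-|x-x_0|^{p'}/\rho^{p'})$ has constant $p$-Laplacian. Hence $-\Delta_pw\le m(\psi_i-w)_+$ in $B_\rho(x_0)$ if $m$ is large. We fix such an $m$. By comparison, $z_i(x_0)\ge2M$, and therefore $\max_iz_i\ge2M$ on $\Sigma$.

Now choose $\delta<h$ so that the compact sets $\{z_i\ge M\}$ lie in $\{x_n>\delta\}$. If $u$ is as in (b), Theorem \ref{comp}(i) gives $z_i\le u+M$ for every $i$. This proves (b).

Extended by zero, $z_i$ is a nonnegative weak subsolution in $\{|x|>\frac32\}$. The local boundedness estimate \cite[Theorem 3.34]{HKM} gives
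$$\sup_{|x|\ge2}z_i\le C\|z_i\|_{L^p(B^+)}\le CM\|v_i\|_{L^p(B^+)}\le\eta,$$
where $\eta>0$ is at our disposal. For $\kappa\ge0$, let $Z_i^\kappa$ solve $-\Delta_pZ=g_i+\kappa$ in $B^+$ with boundary values $(|x|-3)_+$. Then $0\le Z_i^0\le1+z_i$.

The odd reflection of $Z_i^0$ is $p$-harmonic in the annulus $\{2<|x|<3\}$, is at most $1+\eta$ there, and vanishes on $\{x_n=0\}$. Harnack's inequality for $1+\eta-Z_i^0$ gives $Z_i^0\le(1-c)(1+\eta)$ on $\{|x|=\frac52\}$, with $c=c(n,p)\in(0,1)$. Take $\eta=c/2$ and $\theta=1-c/2$. Then $Z_i^0<\theta$ on this hemisphere, boundary included.

As $\kappa\to0$, $Z_i^\kappa\to Z_i^0$ in $W^{1,p}(B^+)$. The convergence is uniform, because these functions are uniformly H\"older continuous on $\overline{B^+}$. Hence (a) holds with $Z_i=Z_i^\kappa$ for small $\kappa>0$.
\end{proof}

Next we insert many small copies of these functions into the explicit solution
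$$V(x)=(\sigma\tau^{p-1})^{\frac1{q-p+1}}|x|^{-\tau}$$
of $-\Delta_pV=V^q$. Let $B^*$ be the ball of radius $\frac1{16}$ centered at $2e_1+\frac14e_n$.

\begin{lemma}\label{layer}
For every $M>0$ there are a compact set $K\subset H$ containing $2B^*$, nonnegative functions $F_1,\dots,F_N\in C_c(H)$ supported in $K\cap\{1<|x|<3\}$, and nonnegative functions $U_1,\dots,U_N\in C(H)\cap W^{1,p}_{\rm loc}(H)$ such that:

{\rm(a)} $-\Delta_pU_i\ge U_i^q+F_i$ in $H$, and $U_i$ is bounded in $\{1<|x|<3\}$ and equal to $V$ outside a smaller closed annulus;

{\rm(b)} if $u\ge0$ is $p$-superharmonic near $K$ and $\mu[u]\ge\sum F_i$, then $u\ge cM$ on $B^*$, where $c=c(n,p,q)>0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{cell} with the given $M$. For small $r>0$, let $y_k$ be the points of $10r\,\mathbf Z^{n-1}\times\{0\}$ with $|y_k-2e_1|\le\frac34$. The cells $y_k+rB^+$ have disjoint closures. Put $b_k=\theta^{-1/2}V(y_k)$ and
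$$Z_{ik}(x)=b_kZ_i\Big(\frac{x-y_k}r\Big),\qquad F_i(x)=\sum_kb_k^{p-1}r^{-p}g_i\Big(\frac{x-y_k}r\Big).$$
If $r$ is small enough, then on the closure of the $k$th cell
$$\theta b_k<V<b_k,\qquad Z_{ik}^q\le b_k^{p-1}r^{-p}\kappa.$$
In particular, $-\Delta_pZ_{ik}\ge Z_{ik}^q+F_i$ in that cell. Define
$$U_i=\begin{cases}Z_{ik}&\text{if }|x-y_k|\le\frac52r,\\ \min\{Z_{ik},V\}&\text{if }\frac52r<|x-y_k|<4r,\\ V&\text{outside the cells}.\end{cases}$$
By Lemma \ref{cell}(a), $U_i=Z_{ik}$ near the inner hemisphere and $U_i=V$ near the outer one. Between the two, $F_i=0$, and both $Z_{ik}$ and $V$ are weak supersolutions of $-\Delta_pw=U_i^q$. Hence so is their minimum. This proves (a).

For (b) we use the following observation. Suppose that $u\ge0$ is $p$-superharmonic near the closed half-ball $x_0+\overline{B_\rho(0)\cap H}$ and that $u\ge M'$ on its flat face. Comparing $u$ with the $p$-harmonic function with boundary values $M'(1-|x-x_0|/\rho)$, we get
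\begin{equation}\label{halfball}
u\ge c(n,p)M'\qquad\text{on }B_{\rho/4}(x_0+\tfrac\rho2e_n).
\end{equation}

Let $K=\{|x|\le4,\ x_n\ge\delta r\}$, and let $u$ be as in (b). By Lemma \ref{cell}(b), $u\ge b_kM$ on $y_k+r\Sigma$. By \eqref{halfball}, $u\ge cM$ on the ball of radius $r/4$ centered at $y_k+r(h+\frac12)e_n$. Applying \eqref{harnack} along a chain of boundedly many balls, we obtain $u\ge cM$ on the disc $\{x_n=r,\ |x'-y_k'|\le10\sqrt n\,r\}$. These discs cover the flat face of the half-ball of radius $\frac12$ centered at $2e_1+re_n$. A second application of \eqref{halfball} gives $u\ge cM$ on $B^*$, provided $r<\frac1{16}$. None of the constants $c$ depends on $M$ or $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Translate a point of $\overline\Om$ with the least $x_n$ to the origin. Then $\Om\subset H$. Since $\partial\Om$ is $C^1$, every compact subset of $H$ lies in $r^{-1}\Om$ for all small $r$.

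Let $K^j$, $F_i^j$, $U_i^j$ be given by Lemma \ref{layer} with $M=j$. For radii $r_j$ to be chosen, with $r_{j+1}<r_j/4$ and $r_jK^j\subset\Om$, set
$$f_i(x)=\sum_{j\ge1}r_j^{-\tau q}F_i^j(x/r_j).$$
Let $U_i(x)=r_j^{-\tau}U_i^j(x/r_j)$ in the annuli $\{r_j<|x|<3r_j\}$, and $U_i=V$ elsewhere. The dilation $u\mapsto r^{-\tau}u(\cdot/r)$ preserves the equation and leaves $V$ unchanged. Hence $f_i\in C(\Om)$ and $-\Delta_pU_i\ge U_i^q+f_i$ in $\Om$.

Let $f^j$ be the sum over $i$ of the $j$th terms of $f_i$. With constants $C_j$ independent of $r_j$, we have
\begin{gather*}
\int_{\Om\cap\{r_j<|x|<3r_j\}}U_i^qdx\le C_jr_j^\sigma,\qquad\int_{B_r(x)}f^jdy\le C_j\min\{r,r_j\}^\sigma,\\
\|f^j\|_{L^a}\le C_jr_j^{\frac na-\tau q}\qquad(a\ge1).
\end{gather*}
Recall that $\sigma>0$, $\phi\ge1$, and $\phi(r)\to\infty$ as $r\to0$. Fix exponents $1\le a_j\uparrow n/(\tau q)$, $a_j<n/(\tau q)$. We may choose $r_j$ so small that the first quantity is at most $2^{-j}$, the second is at most $2^{-j}r^\sigma\phi(r)$ for all $r\le1$, and the third is at most $2^{-j}$ for $a=a_j$. This gives (iii). Since $V\in L^q(\Om)$, it also gives $U_i\in L^q(\Om)$, so (i) follows from Theorem \ref{least}.

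Suppose that $u$ is a supersolution of $-\Delta_pu=u^q+\ep f$ in $\Om$. Near $K^j$, the function $u_j(x)=r_j^\tau u(r_jx)$ satisfies
$$\mu[u_j]\ge u_j^q+\ep\sum_iF_i^j.$$
By Lemma \ref{layer}(b), $u_j\ge c\,\ep^{1/(p-1)}j$ on $B^*$. By \eqref{apriori}, $\int_{B^*}u_j^qdx$ is bounded independently of $j$. This contradiction proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{nocap}]
Let $m$ be the largest index for which $f_1+\dots+f_m$ is admissible. Then $1\le m<N$, and the functions $f_1+\dots+f_m$ and $f_{m+1}$ have the required properties. The last assertion follows, since a condition $\om(E)\le C\,\mathcal C(E)$ is preserved under addition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nopot}]
Fix any $q>q_*$. Let $f_i$ and $f$ be as in Theorem \ref{counter}, and let $u_i=\G(u_i^q+f_i)$ be the corresponding solutions. If $K$ existed, the function $U=\G(\sum u_i^q+f)$ would satisfy $U\le C\sum u_i$, and hence $\mu[U]\ge c\,U^q+f$. For small $\lambda>0$ we would get $\mu[\lambda U]\ge(\lambda U)^q+\lambda^{p-1}f$, contrary to Theorem \ref{counter}(ii).
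\end{proof}

\end{document}
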